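\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{art}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kbar}{\overline K}
\newcommand{\hh}{\hat h}
\newcommand{\ms}{\mathscr}
\DeclareMathOperator{\trop}{\overline{trop}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\End}{End}

\title[A polynomial geometric Bogomolov bound]{A polynomial bound in the geometric Bogomolov conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
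Let $A$ be an abelian variety over the function field of a curve in characteristic $p>0$. We show that the essential minimum of the N\'eron--Tate height on a subvariety $X$ is at least $c\deg(X)^{-\kappa}$, with $\kappa$ depending only on $\dim(A)$, unless $X$ is the sum of a coset and a subvariety of the constant part of $A$. Nothing is assumed about the reduction or the Newton polygon of $A$. This makes the theorem of Xie and Yuan quantitative, and the proof does not use the Manin--Mumford conjecture. We also show that $\kappa$ has to grow with the dimension.
\end{abstract}

\keywords{Abelian varieties, Bogomolov conjecture, toric metrics, positive characteristic}
\subjclass{Primary 14G40; Secondary 11G10, 14G17, 14G22}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{essential minimum} $\mu(X)$ of a subvariety $X$ of an abelian variety is the infimum of the numbers $t$ such that the points of N\'eron--Tate height at most $t$ are Zariski dense in $X$. Over a number field, Ullmo \cite{Ul} and Zhang \cite{Zh2} proved that it vanishes only for torsion cosets. David and Philippon \cite{DP} then showed that $\mu(X)$ is bounded below by a negative power of the degree if $X$ is not a coset. The expected exponent is at most $1$, see \cite{Ga} for results in this direction.

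Over function fields, even the qualitative statement is recent. Gubler \cite{Gu1} proved it for abelian varieties with a totally degenerate place. Using the canonical measures from \cite{Gu3}, Yamaki \cite{Ya1} reduced it to the case of good reduction everywhere, and he settled curves and divisors \cite{Ya2}. The proof was completed in characteristic $0$ in \cite{GH,CGHX} and in all characteristics by Xie and Yuan \cite{XY}, whose argument ends with an appeal to the Manin--Mumford conjecture. Lin, Lu and Yap \cite{LLY} have obtained uniform height gaps in arbitrary characteristic by working over globally valued fields. Explicit bounds exist for curves in their Jacobians, see for example \cite{LSW}. For general subvarieties in characteristic $p$, these works do not give a rate in terms of the degree, as far as we know. The goal of this paper is to prove a polynomial one.

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $K$ be the function field of a curve over $k$. Let $A$ be an abelian variety of dimension $g$ over $\Kbar$ with an ample symmetric line bundle $L$. An abelian variety is \emph{constant} if it is defined over $k$. We write $A^{\rm c}$ for the largest abelian subvariety of $A$ isogenous to a constant one, that is, for the image of the $\Kbar/k$-trace. A \emph{coset} is a translate of an abelian subvariety. We call a subvariety of $A$ \emph{exceptional} if it is the sum of a coset and a subvariety of $A^{\rm c}$. If $A^{\rm c}=0$, then the exceptional subvarieties are the cosets.

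\begin{thm} \label{main}
There are $\kappa>0$, depending only on $g$, and $c>0$, depending on $A$ and $L$, such that every non-exceptional closed subvariety $X$ of $A$ satisfies
$$\mu_L(X)\geq c\,\deg_L(X)^{-\kappa}.$$
\end{thm}

The field of definition of $X$ is arbitrary and may be inseparable over $K$. No such bound holds for the exceptional subvarieties, even if we discard those with $\mu_L(X)=0$. Indeed, one may divide a coset by a large integer, or replace a subvariety of a constant abelian variety by an inverse Frobenius twist. Both operations keep the degree and make $\mu_L(X)$ arbitrarily small.

Let $X^\circ$ be the complement in $X$ of all positive dimensional cosets contained in $X$.

\begin{cor} \label{count}
Assume $A^{\rm c}=0$. There are $\kappa>0$, depending only on $g$, and $c>0$, depending on $A$ and $L$, such that for every closed subvariety $X$ of degree $d$ and every $a\in A(\Kbar)$, we have
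$$\#\{x\in X^\circ(\Kbar)\mid \hh_L(x-a)\leq c\,d^{-\kappa}\}\leq c^{-1}d^{\kappa}.$$
\end{cor}

Our exponent can be computed from the proof, but it is large, and we do not determine the optimal one. The next result shows that the optimal one is governed by phenomena which are absent over number fields.

\begin{thm} \label{slopes}
Assume $g\geq 2$ and $A^{\rm c}=0$, and let $\sigma<\frac12$ be the smallest Newton slope of $A$. Then the inequality of Theorem \ref{main} can hold for $A$ only if
$$\kappa\geq \frac{2-2\sigma}{1-2\sigma}.$$
For every $p$ and every odd $g\geq 3$, there are $K$ and $A$ for which this forces $\kappa\geq g+1$.
\end{thm}

We first prove Theorem \ref{main} for an ample prime divisor $D$. If $A$ degenerates at some place, the theta function of $D$ defines a toric metric in the sense of Gubler and Stadl\"oder \cite{GS}. We intersect four pull-backs of this metric on $A^3$. Their formula for Monge--Amp\`ere measures then bounds the height of $D$ from below by a sum of fourth powers of Fourier coefficients on the skeleton.

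If $A$ has good reduction everywhere, we embed the quotient of $A$ by the stabilizer using products of translates of the theta function. This is Lefschetz's construction, and its use for theta functions of small height appears in \cite{LLY}. The adjunction formula bounds the Faltings height of the quotient by the height of $D$. In characteristic $p$, Faltings heights can accumulate at $0$ in an isogeny class. We show that they do so at most polynomially fast, using Oort's minimal $p$-divisible groups \cite{O2} and the familiar splitting of the slope filtration after a Frobenius pull-back, compare \cite{OZ}.

It remains to produce a small divisor from a small subvariety. Taking sums and fibers as in \cite{XY}, one arrives at a generically finite cover of an abelian variety. We show with the Hodge index theorem that such a cover has a small branch divisor. This step replaces the Manin--Mumford conjecture. The idea of reaching codimension one through purity of the branch locus is borrowed from Castle's work on Zilber's trichotomy \cite{Ca}.

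Section \ref{prel} collects the facts we need on heights and toric metrics. Section \ref{degenerate} treats divisors in the degenerate case. Section \ref{isogeny} deals with isogenies and Section \ref{good} with divisors in the case of good reduction. Fibers and branch divisors are studied in Section \ref{branch}. We prove Theorem \ref{main} in Section \ref{reduction}, and Corollary \ref{count} and Theorem \ref{slopes} in Section \ref{last}.

\section{Notation and preliminaries} \label{prel}

\subsection{Basic conventions}

Varieties are integral and, unless stated otherwise, defined over $\Kbar$. Subvarieties are closed. In every argument, we fix finitely many abelian varieties with ample symmetric line bundles, and finitely many homomorphisms between them. Products carry the exterior tensor product of the line bundles, and we often omit the line bundle from the notation. The letters $c,C$ denote positive constants depending only on the fixed data, and $\kappa$ denotes a positive exponent depending only on the dimensions. They may change from line to line. A finite extension of $K$ only rescales heights, so we assume that the fixed data are defined and have semiabelian reduction over $K$.

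For a place $w$ of a finite extension $K'$ lying over the place $v$ of $K$, we use the absolute value extending $e^{-{\rm ord}_v}$ and the weight $n_w\coloneqq[K'_w:K_v]/[K':K]$. We have $\sum_{w|v}n_w=1$.

An effective divisor on $A$ is ample if and only if its stabilizer is finite \cite[\S 6]{Mu}. We write $M\leq M'$ if $M'-M$ is nef. A nef class $M$ satisfies $M\leq C(M\cdot L^{g-1})L$, since its eigenvalues with respect to $L$ are non-negative and hence bounded by their sum. If $f$ is a fixed homomorphism, then $f(X)$ and all irreducible components of fibers of $f|_X$ have degree at most $C\deg(X)$ by B\'ezout's theorem.

\subsection{Heights}

\begin{art} \label{heights}
We refer to \cite{Zh1}, \cite{Gu1} and \cite{Gu2} for the following. For line bundles $\overline L_i$ with integrable adelic metrics and an $e$-dimensional cycle $X$, the height $\langle\overline L_0\cdots\overline L_e\,|\,X\rangle$ is multilinear and symmetric. If the metrics come from a projective model over the curve with function field $K'$, then it is the intersection number on the closure of $X$ divided by $[K':K]$. If the section $s$ of $L_0$ does not vanish on any component of $X$, then \cite{CT}
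\begin{equation} \label{induction}
\langle\overline L_0\cdots\overline L_e\,|\,X\rangle=\langle\overline L_1\cdots\overline L_e\,|\,{\rm div}(s).X\rangle-\sum_w n_w\int_{X_w^{\rm an}}\log\|s\|\,c_1(\overline L_1)\wedge\dots\wedge c_1(\overline L_e).
\end{equation}

For a rigidified symmetric line bundle $M$ on $A$, we write $\overline M$ for $M$ with its canonical metrics. If $\ms M$ is any model of $M$, then $\overline M$ is the uniform limit of the models $m^{-2}[m]^*\ms M$. The number $\langle\overline M_0\cdots\overline M_e\,|\,X\rangle$ is non-negative if all $M_i$ are nef and $X$ is effective, and it is $0$ for $X=A$. We set $\hh_L(X)\coloneqq\langle\overline L^{e+1}\,|\,X\rangle$. For a subvariety $X$, Zhang's inequalities say
\begin{equation} \label{zhang}
\frac{\hh_L(X)}{(e+1)\deg_L(X)}\leq\mu_L(X)\leq\frac{\hh_L(X)}{\deg_L(X)}.
\end{equation}
They hold as well for the standard height on $\PP^n$.
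\end{art}

\begin{art} \label{faltings}
If $A$ extends to an abelian scheme over the projective curve with function field $K'$, then its \emph{Faltings height} $h_F(A)$ is the degree of the Hodge bundle divided by $[K':K]$. It does not change under isogenies of degree prime to $p$. Since $\det H^1_{\rm dR}=H^{2g}_{\rm dR}$ is trivial, the Hodge filtration gives $h_F(A^\vee)=h_F(A)$. Zarhin's variety $Z(A)\coloneqq(A\times A^\vee)^4$ has a principal polarization \cite{Za} and height $8h_F(A)$. The Hodge line bundle is ample on the minimal compactification of the moduli space \cite[V.2.5]{FC}. Hence $h_F(A)>0$ unless $Z(A)$, and with it $A$, is constant.
\end{art}

\subsection{Toric metrics}

\begin{art} \label{toric}
We fix a place $v$ and work over the completed algebraic closure of $K_v$. Let $\trop\colon A^{\rm an}\to\T=N_\R/\Lambda$ be the canonical tropicalization. It identifies the skeleton of $A^{\rm an}$ with the real torus $\T$, whose dimension is the toric rank at $v$. Let $d\omega$ be the Haar probability measure on $\T$, and let $N^\vee$ be the dual of the cocharacter lattice $N$.

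A line bundle $M$ defines a symmetric bilinear form $b_M$ on $N_\R$, additive in $M$. Let $M$ be ample and symmetric. Then $b_M$ is positive definite, and the canonical metric corresponds to a quadratic function $f_M$ on $N_\R$ with Hessian $b_M$. For a continuous function $\varphi$ on $\T$, let $\overline M(\varphi)$ be $M$ with the toric metric $e^{-\varphi\circ\trop}\|\ \|_M$. This metric is semipositive if $f_M+\varphi$ is convex \cite[Theorem 1.1]{GS}. The measure $c_1(\overline M)^{\wedge g}$ is the Haar measure of mass $(M^g)$ on the skeleton \cite[\S 7]{Gu3}. If $\varphi$ is smooth and $f_M+\varphi$ is convex, then \cite[Theorem 1.3]{GS} for $X=A$ therefore gives
\begin{equation} \label{MA}
\trop_*\,c_1(\overline M(\varphi))^{\wedge g}=(M^g)\,\frac{\det(b_M+\Hess\varphi)}{\det(b_M)}\,d\omega.
\end{equation}

We write $dd^c\varphi$ for $c_1(\overline M(\varphi))-c_1(\overline M)$. For smooth $\varphi_i$ and symmetric $M_i$, we get
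\begin{equation} \label{mixed}
\trop_*\Bigl(\bigwedge_{i\leq j}dd^c\varphi_i\wedge\bigwedge_{j<i\leq g}c_1(\overline M_i)\Bigr)=\Psi(\Hess\varphi_1,\dots,\Hess\varphi_j)\,d\omega
\end{equation}
with a multilinear form $\Psi$ which does not depend on $\omega$. Indeed, if all $M_i$ are equal and ample, we extract the coefficient of $t_1\cdots t_j$ in \eqref{MA} for $\varphi=\sum t_i\varphi_i$. The general case follows by polarization.
\end{art}

\begin{art} \label{theta}
For a non-zero section $s$ of the ample symmetric line bundle $M$, let $u_s(\omega)$ be the maximum of $\log\|s\|_M$ on $\trop^{-1}(\omega)$. The Fourier expansion of $s$ on the Raynaud extension shows that the maximum is attained on the skeleton and that $f_M+u_s$ is locally the maximum of finitely many affine functions with slopes in $N^\vee$, see \cite{BL} and \cite{FRSS}.
\end{art}

\subsection{Polynomial gaps}

\begin{definition} \label{control}
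A set of subvarieties of the fixed abelian varieties has a \emph{polynomial gap} if $\mu(X)\geq c\deg(X)^{-\kappa}$ for all its members. We say that a subvariety $X$ of degree $d$ \emph{controls} a subvariety with a given property if, whenever $\mu(X)<\varepsilon\leq1$, there is $X'$ with this property such that
$$\deg(X')\leq Cd^{\kappa},\qquad\mu(X')\leq Cd^{\kappa}\sqrt\varepsilon.$$
Here $C$ and $\kappa$ are understood to be independent of $X$ and $\varepsilon$.
\end{definition}

If every member of a set $\ms X$ controls a member of a set with a polynomial gap, then $\ms X$ has a polynomial gap. We will apply this several times in a row, always a number of times bounded in terms of $g$. Clearly, $X$ controls its image under a fixed homomorphism and its powers $X^j$ for $j\leq g$.

\section{Divisors on degenerate abelian varieties} \label{degenerate}

In this section, we have $g\geq2$, and $D$ is an ample prime divisor of degree $d$ on $A$, defined over $K'$. Let $s$ be a section of the ample symmetric line bundle $M\coloneqq\ms O(D+[-1]^*D)$ with divisor $D+[-1]^*D$. Note that $M\leq CdL$.

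\begin{art} \label{mean}
For a place $w$ of $K'$, we write the function $u_s$ at $w$ as $c_w+\varphi_w$, where $c_w\in\R$ and $\varphi_w$ has mean value $0$. At places of good reduction, $\T$ is a point and $\varphi_w=0$. Since $\langle\overline M\,\overline L^g\,|\,A\rangle=0$, formula \eqref{induction} gives
\begin{equation} \label{eta}
\eta\coloneqq\sum_wn_wc_w=\frac{2\,\hh_L(D)}{(L^g)}.
\end{equation}
We use the euclidean structure $b_L$ on $N_\R$. The characters of $\T$ are $e^{2\pi i\langle\chi,\omega\rangle}$ for $\chi$ in the dual lattice of $\Lambda$, and $\hat\varphi_w(\chi)$ denotes the Fourier coefficient. The torus $\T$ and its euclidean structure depend only on the place of $K$ below $w$.
\end{art}

\begin{prop} \label{quartic}
We have $\sum_wn_w\sum_\chi|\hat\varphi_w(\chi)|^4|\chi|^6\leq Cd^3\,\hh_L(D)$.
\end{prop}

\begin{proof}
Let $\psi_w$ be a Fej\'er mean of $\varphi_w$ and let $\delta_w\coloneqq\sup|\varphi_w-\psi_w|$. Then $\psi_w$ is a trigonometric polynomial of mean value $0$. It is an average of translates of $\varphi_w$, so $f_M+\psi_w$ is convex. Let $\widetilde M$ be $M$ with the metric $\overline M(c_w+\delta_w+\psi_w)$ at every $w$. It is semipositive, and $s$ has norm at most $1$ everywhere.

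Let $\pi_1,\dots,\pi_4\colon A^3\to A$ send $(x,y,z)$ to $x$, $y$, $z$ and $x+y-z$, and let $L'\coloneqq L\boxtimes L\boxtimes L$. We consider
$$I\coloneqq\langle\pi_1^*\widetilde M\cdots\pi_4^*\widetilde M\cdot\overline{L'}^{\,3g-3}\,|\,A^3\rangle.$$
The divisors of the four sections $\pi_i^*s$ intersect properly. This is clear for the first three. For the last one, note that $D\pm D=A$, because $D$ has positive dimension and finite stabilizer. Applying \eqref{induction} four times, we see that $I$ is at least the canonical height of an effective cycle. Hence $I\geq0$.

Now we expand $I$ by multilinearity. The term with canonical metrics only is $0$. A non-empty set $J\subset\{1,2,3,4\}$ with largest element $j$ contributes
$$\sum_wn_w\int(c_w+\delta_w+\psi_w\circ\pi_j)\bigwedge_{i\in J\setminus\{j\}}dd^c(\psi_w\circ\pi_i)\wedge\bigwedge_{i\notin J}c_1(\pi_i^*\overline M)\wedge c_1(\overline{L'})^{\wedge(3g-3)}.$$
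The total mass of the measure is $0$ if $\#J>1$ and at most $Cd^3$ if $\#J=1$. So the constants contribute at most $Cd^3(\eta+\sum n_w\delta_w)$ in all. If $\#J\leq3$, then $(\pi_i)_{i\in J}\colon\T^3\to\T^J$ is surjective. By \eqref{mixed}, the density of the measure is a function of the $\pi_i$ with $i\in J\setminus\{j\}$, and hence the integral of $\psi_w\circ\pi_j$ vanishes. If $\#J=4$, then \eqref{MA} shows that the density is $\gamma\,\Delta\psi_w(x)\Delta\psi_w(y)\Delta\psi_w(z)$ with $\gamma>0$ depending only on $g$ and $(L^g)$. Finally,
$$\iiint\psi_w(x+y-z)\,\Delta\psi_w(x)\,\Delta\psi_w(y)\,\Delta\psi_w(z)\,dx\,dy\,dz=-(4\pi^2)^3\sum_\chi|\hat\psi_w(\chi)|^4|\chi|^6.$$
We insert this in $I\geq0$, let the order of the Fej\'er means tend to infinity and use \eqref{eta}.
\end{proof}

\begin{lem} \label{coefficient}
If the toric rank at $w$ is $r\geq1$, then $|\hat\varphi_w(\chi)|\geq c\,d^{-4r-1}$ for some $\chi\neq0$.
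\end{lem}

\begin{proof}
Let $\varphi\coloneqq\varphi_w$. We have $b_M\leq nb_L$ with $n\coloneqq Cd$. If $\varphi$ has gradient $\xi$ at $\omega$, then convexity of $f_M+\varphi$ gives
$$\varphi(\omega+\lambda)\geq\varphi(\omega)+\langle\xi,\lambda\rangle-\tfrac n2|\lambda|^2\qquad(\lambda\in N_\R).$$
Letting $\pm\lambda$ run through a basis of $\Lambda$, we get $|\xi|\leq Cn$, so $\varphi$ is $Cn$-Lipschitz. Taking $\lambda=\xi/n$, we get $\max\varphi-\min\varphi\geq|\xi|^2/2n$. By \ref{theta}, we have $\xi+\nabla f_M(\omega)\in N^\vee$ for $\omega$ in a dense open set. As $\nabla f_M$ is an affine bijection onto $N_\R^\vee$, we may choose $\omega$ with $|\xi|\geq c$. Thus $\sup|\varphi|\geq c/n$.

The Fej\'er mean of order $m$ differs from $\varphi$ by at most $Cnm^{-1/2}$. For a suitable $m\leq Cn^4$, it therefore has sup-norm at least $c/2n$. It has at most $(2m+1)^r$ terms, with coefficients bounded by the $|\hat\varphi(\chi)|$, and the claim follows.
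\end{proof}

We sum over the places $w$ above one place of $K$ and use \eqref{zhang} to obtain:

\begin{cor} \label{bad divisors}
If $g\geq2$ and $A$ has toric rank $r\geq1$ at some place, then every ample prime divisor $D$ of degree $d$ satisfies $\mu_L(D)\geq c\,d^{-16r-8}$. \qed
\end{cor}

\section{Faltings heights in an isogeny class} \label{isogeny}

All abelian varieties over $\Kbar$ in this section have good reduction everywhere.

\begin{art} \label{minimal}
Over an algebraically closed field, every isogeny class of $p$-divisible groups contains, up to isomorphism, a unique \emph{minimal} group. It is defined over $\mathbb F_p$. We use three facts about groups of height $h$.
\begin{itemize}
\item[(a)] A minimal group is the direct sum of its isoclinic parts. For $s\coloneqq h!$, the quasi-isogeny $p^{-t}F^s$ is an isomorphism on the part of slope $t/s$, where $F$ is the relative Frobenius. This is immediate from the definition in \cite{O2}.
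\item[(b)] A group whose $p$-kernel is isomorphic to that of a minimal group is minimal \cite{O2}. In particular, minimality is a constructible condition in families.
\item[(c)] Every group has an isogeny to a minimal group of degree bounded in terms of $h$ and $p$, see \cite{LNV}.
\end{itemize}
\end{art}

\begin{lem} \label{rigid}
For all $g$ and $j$, there is $C$ with the following property. If $P$ is principally polarized of dimension $g$, if $G\subset P$ is a subgroup scheme of order $p^j$ and if $(P/G)[p^\infty]$ is minimal, then $h_F(P/G)\leq C\,h_F(P)$.
\end{lem}

\begin{proof}
Let $\ms S$ be the moduli scheme over $k$ of principally polarized abelian varieties with a level structure, for a fixed level $\geq3$ prime to $p$. Let $\ms T\to\ms S$ be the projective scheme of subgroups of order $p^j$. On $\ms T$, we have the Hodge line bundles $\lambda$ and $\lambda'$ of the universal abelian scheme and of its quotient. The pair $(P,G)$ gives a morphism from a projective curve to $\ms T$, and we have to show $\deg\lambda'\leq C\deg\lambda$ on this curve.

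Its generic point lies in the constructible set $\ms T^0$ where the quotient has minimal $p$-divisible group. The geometric fibers of $\ms T^0\to\ms S$ are finite. Indeed, the subgroups in such a fiber are kernels of homomorphisms to one fixed minimal group. These homomorphisms form a finitely generated $\Z_p$-module, and a kernel of order $p^j$ is determined by the class modulo $p^j$.

We prove the inequality for the curves in an irreducible closed subset $V$ of $\ms T$ by noetherian induction. We may assume that $\ms T^0\cap V$ is dense in $V$, and then $V\to\ms S$ is generically finite onto its image. We choose a projective compactification of $V$ which maps to the minimal compactification of $\ms S$ and to which $\lambda'$ extends. There $\lambda$ is big, so $C\lambda-\lambda'$ has a non-zero section for some $C$. This gives the inequality for all curves outside the zero locus. The remaining curves lie in a proper closed subset of $V$.
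\end{proof}

\begin{lem} \label{field}
Let $\ms G$ be a $p$-divisible group of height $h$ over $K$ which is minimal over $\Kbar$. Let $G\subset\ms G_{\Kbar}$ be a subgroup of order $p^n$ with minimal quotient. Then $G$ is defined over an extension of $K$ of degree at most $p^{n(h!+h^2)}$.
\end{lem}

\begin{proof}
By uniqueness of minimal groups, $G$ is the kernel of some $\alpha\in\End(\ms G_{\Kbar})$, and hence of its restriction to $\ms G[p^n]$. As $\End(\ms G_{\Kbar})$ is free of rank at most $h^2$ over $\Z_p$, the group $G$ has at most $p^{nh^2}$ conjugates. Let $s\coloneqq h!$ and $K_n\coloneqq K^{1/p^{sn}}$. Since $[K_n:K]=p^{sn}$, it suffices to show that $\alpha|_{\ms G[p^n]}$ is defined over the separable closure of $K_n$.

We write $\ms G_{\Kbar}=\ms G_1\oplus\dots\oplus\ms G_m$ with $\ms G_i$ of slope $t_i/s$ and $t_1>\dots>t_m$. Then $\Phi_i\coloneqq p^{-t_i}F^s$ is an isogeny on $\ms G_{\leq i}\coloneqq\ms G_1\oplus\dots\oplus\ms G_i$, which is an isomorphism on $\ms G_i$ and is divisible by $p$ on $\ms G_{\leq i-1}$. On $\ms G_{\leq i}[p^n]$, its $n$-th iterate thus has kernel $\ms G_{\leq i-1}[p^n]$ and image $\ms G_i[p^n]^{(p^{sn})}$, and this holds for every $n$. By descending induction, the groups $\ms G_{\leq i}$ are defined over $K$. It follows that $\ms G_i[p^n]$ is defined over $K_n$.

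Let $\ms H_i\coloneqq\ms G_{\leq i}/\ms G_{\leq i-1}$. Over $K_n$, we have $\ms G[p^n]=\bigoplus\ms H_i[p^n]$, and $\alpha$ acts through endomorphisms $\alpha_i$ of the $\ms H_i$. They satisfy $\alpha_i^{(p^s)}=\Phi_i\alpha_i\Phi_i^{-1}$, where the isomorphism $\Phi_i$ of $\ms H_i$ is defined over $K$. So the field of definition $K'/K$ of $\alpha_i|_{\ms H_i[p^n]}$ satisfies $K'=K\cdot(K')^{p^s}$ and is separable.
\end{proof}

\begin{prop} \label{isogeny bound}
Assume that $A$ is not isogenous to a constant abelian variety. If $A\to A'$ is an isogeny of degree $N$, then $h_F(A')\geq c\,N^{-\kappa}$.
\end{prop}

\begin{proof}
We add to the fixed data an isogeny $P_0\to Z(A)$ such that $P_0[p^\infty]$ is minimal. By \ref{minimal}(c), there is an isogeny $Z(A')\to P$ of bounded $p$-power degree with $P[p^\infty]$ minimal. Lemma \ref{rigid} gives $h_F(P)\leq C\,h_F(A')$.

There is an isogeny $Z(A)\to Z(A')$ of degree $N^{8g}$, and hence an isogeny $P_0\to P$ of degree at most $CN^{8g}$. Let $G$ be the $p$-primary part of its kernel. Then $P_0/G$ has the same $p$-divisible group and the same height as $P$. By Lemma \ref{field} with $h=16g$, it is defined over a field $K'$ with $[K':K]\leq CN^\kappa$. By \ref{faltings}, the integer $[K':K]\,h_F(P_0/G)$ is positive, which proves the claim.
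\end{proof}

\section{Divisors on abelian schemes} \label{good}

\begin{lem} \label{lefschetz}
Let $E$ be an ample effective divisor on an abelian variety $B$ whose scheme theoretic stabilizer is trivial. Then the linear system spanned by the divisors
$$E_{a,b}\coloneqq T_a^*E+T_b^*E+T_{-a-b}^*E,$$
for torsion points $a,b$ of order prime to $p$, defines a closed immersion.
\end{lem}

\begin{proof}
By the theorem of the cube, the $E_{a,b}$ are the slices of the divisor of one section of a line bundle $\ms O(3E)\boxtimes Q$ on $B\times B^2$. By density of the torsion points, the span does not change if we allow all $(a,b)\in B^2$. It has no base point. Let $x,x'$ be points with values in $\Kbar$, or in the ring of dual numbers, with the same image. Restricting the section to $x$ and to $x'$, we get
$$\sum_{i=1}^3q_i^*T_x^*E=\sum_{i=1}^3q_i^*T_{x'}^*E,$$
where $q_1,q_2,q_3$ send $(a,b)$ to $a$, $b$ and $-a-b$. Divisors pulled back by different $q_i$ have no common component. So $q_1^*T_x^*E$ and $q_1^*T_{x'}^*E$ agree in codimension one, and hence everywhere as the ambient scheme is Cohen--Macaulay. Thus $x-x'$ stabilizes $E$ and $x=x'$.
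\end{proof}

\begin{prop} \label{adjunction}
Assume that $A$ has good reduction everywhere. Let $D$ be an ample effective symmetric divisor with scheme theoretic stabilizer $H$. Then
$$h_F(A/H)\leq3^{g+1}(g+2)\,\frac{(D^g)}{\#H}\cdot\frac{\hh_L(D)}{(L^g)}.$$
\end{prop}

\begin{proof}
The divisor $D$ descends to an ample symmetric divisor $E$ on $B\coloneqq A/H$ with trivial stabilizer and $(E^g)=(D^g)/\#H$. Let $S$ be the smooth projective curve of a sufficiently large finite extension $K'/K$, and let $\pi\colon\ms B\to S$ be the abelian scheme extending $B$. The rigidified extension $\ms M$ of $\ms O(E)$ is nef and satisfies $(\ms M^{g+1})=0$. The closure $\ms E$ of $E$ is a divisor of $\ms M\otimes\pi^*\ms N_0$ for some line bundle $\ms N_0$ on $S$. Pulling back to the abelian scheme of $A$ and intersecting with the $g$-th power of the rigidified extension of $L$, we find
\begin{equation} \label{nu}
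\nu\coloneqq\deg(\ms N_0)=[K':K]\,\hh_L(D)/(L^g).
\end{equation}

Translations by torsion sections preserve the numerical class of $\ms M$. So the closure $\ms E_{a,b}$ of $E_{a,b}$ is a divisor of $\ms M^{3}\otimes\pi^*\ms N_{a,b}$ with $\deg(\ms N_{a,b})=3\nu$. The prime-to-$p$ torsion is dense in every fiber and $\ms E$ contains no fiber, so every point of $\ms B$ is avoided by some $\ms E_{a,b}$. After enlarging $K'$, we therefore find finitely many $\ms E_{a,b}$ without a common point whose generic fibers span the linear system of Lemma \ref{lefschetz}.

Let $\gamma$ be the genus of $S$ and let $\ms N$ be a line bundle of degree $3\nu+2\gamma$. All $\ms N\otimes\ms N_{a,b}^{-1}$ are globally generated. Hence $\ms P\coloneqq\ms M^3\otimes\pi^*\ms N$ is globally generated, and its global sections embed $B$. As $\dim(\ms B)=g+1$, a general choice of $g+2$ sections gives a morphism $f\colon\ms B\to S\times\PP_k^{g+1}$. It is finite because $\ms P$ is relatively ample. It is birational onto its image $\ms Y$, being a general projection on the generic fiber.

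The hypersurface $\ms Y$ is a divisor of $\ms R\boxtimes\ms O(\Delta)$, where $\Delta=3^g(E^g)$ and
$$\deg(\ms R)=(\ms P^{g+1})=(g+1)\Delta\deg(\ms N).$$
Since $\ms B$ is the normalization of $\ms Y$, the line bundle
$$f^*\omega_{\ms Y/S}\otimes\omega_{\ms B/S}^{-1}=\ms P^{\Delta-g-2}\otimes\pi^*\ms R\otimes\omega_{\ms B/S}^{-1}$$
is given by the conductor and is effective. Here $\omega_{\ms B/S}$ is the pull-back of the Hodge line bundle. Intersecting with $\ms M^g$ yields
$$[K':K]\,h_F(B)\leq(g+2)\,\Delta\,(3\nu+2\gamma).$$
Replacing $K'$ by $(K')^{1/p^n}$ multiplies $[K':K]$ and $\nu$ by $p^n$ and leaves $\gamma$ unchanged. The claim follows from \eqref{nu} for $n\to\infty$.
\end{proof}

\begin{thm} \label{divisors}
If $g\geq2$ and $A$ is not isogenous to a constant abelian variety, then the ample prime divisors of $A$ have a polynomial gap.
\end{thm}

\begin{proof}
By Corollary \ref{bad divisors}, we may assume that $A$ has good reduction everywhere. Let $D$ be an ample prime divisor of degree $d$. The symmetric divisor $D+[-1]^*D$ has self-intersection at most $Cd^g$, and this also bounds the order of its stabilizer $H$. Propositions \ref{isogeny bound} and \ref{adjunction} give $c\,d^{-\kappa}\leq h_F(A/H)\leq Cd^g\,\hh_L(D)$, and we conclude with \eqref{zhang}.
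\end{proof}

\section{Fibers and branch divisors} \label{branch}

In this section, $f\colon A\to B$ is a fixed homomorphism of abelian varieties.

\begin{lem} \label{fibers}
Let $X\subset A$ be a subvariety of degree $d$ with $\mu(X)<\varepsilon$. Let $Y\coloneqq f(X)$ and $r\coloneqq\dim(X)-\dim(Y)$. Then for a Zariski dense set of $y\in Y(\Kbar)$, all irreducible components $V$ of the fiber $X_y$ satisfy
$$\dim(V)=r,\qquad\deg(V)\leq Cd,\qquad\mu(V)\leq Cd\,\varepsilon.$$
\end{lem}

\begin{proof}
Let $e\coloneqq\dim(Y)$, and let $U$ be any dense open subset of $Y$ over which $X$ is flat. We fix an embedding $B\subset\PP^n$ by a symmetric line bundle $M$. For $m\geq1$, let $\ms X_m$ be a projective model of $X$ on which $[m]\circ f$ induces a morphism to $\PP^n_k$, and let $m^2\ms M_m$ be the pull-back of $\ms O(1)$. We may assume that $\ms X_m$ also carries the nef $\mathbb Q$-line bundle $\ms L_m\coloneqq m^{-2}[m]^*\ms L$, where $\ms L$ is a fixed nef model of $L$.

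We choose $e$ general hyperplanes of $\PP^n_k$. Their pull-backs by $[m]$ cut out on $Y$ an effective $0$-cycle $\sum a_y[y]$ of degree $m^{2e}\deg_M(Y)$ with support in $U$. On $\ms X_m$, they cut out an effective cycle with generic fiber $\sum a_y[X_y]$. Since $\ms L_m$ is nef, the vertical components contribute non-negatively, and so one of these points $y$ satisfies
$$\langle\ms L_m^{r+1}\,|\,X_y\rangle\leq\langle\ms L_m^{r+1}\ms M_m^e\,|\,X\rangle.$$
For $m\to\infty$, the right hand side tends to $\langle\overline L^{r+1}(f^*\overline M)^e\,|\,X\rangle\leq C\,\hh_L(X)\leq Cd\,\mu(X)$. The left hand side differs from $\hh_L(X_y)$ by $o(1)$, because the degree of $X_y$ is constant on $U$. For large $m$, we get $\hh_L(X_y)\leq Cd\,\varepsilon$, and \eqref{zhang} proves the claim.
\end{proof}

The next lemma is an application of the Hodge index theorem in the spirit of \cite{YZ}.

\begin{lem} \label{contracted}
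Let $W\subset A$ be a subvariety of degree $d$ with $f(W)\neq\{0\}$, and let $R\subset W$ be a subvariety of codimension one with $f(R)=\{0\}$. Then for $\varepsilon\coloneqq\mu(W)$, we have
$$\mu(R)\leq Cd^2(\varepsilon+\sqrt\varepsilon).$$
\end{lem}

\begin{proof}
The N\'eron model of $B$ is quasi-projective \cite[6.4]{BLR}. We fix a projective model $\ms B$ containing it as an open subset, with an ample line bundle $\ms H$ whose generic fiber $M$ is symmetric. Let $\ms E$ be the exceptional divisor of the blow-up of $\ms B$ in the zero section. Replacing $\ms H$ by a power, we may assume that $\ms H-\ms E$ is nef.

Let $n\coloneqq\dim(W)$ and let $W'$ be the blow-up of $W$ in $f^{-1}(0)$. We denote by $\mathsf L,\mathsf M,\mathsf H,\mathsf E$ the pull-backs to $W'$ of the metrized line bundles $\overline L,\overline M,\ms H,\ms O(\ms E)$, and by $\mathsf F$ the class of a fiber. On their span, we consider
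$$Q(x,y)\coloneqq\langle x\cdot y\cdot\mathsf L^{n-1}\,|\,W'\rangle.$$
By the Hodge index theorem on models and passage to the limit, $Q$ has at most one positive eigenvalue. We have $Q(\mathsf F,\mathsf F)=0$ and $Q(\mathsf F,\mathsf L)=d>0$, so $Q$ is negative semidefinite on the orthogonal complement of $\mathsf F$. The integers $a\coloneqq Q(\mathsf F,\mathsf M)$ and $b\coloneqq Q(\mathsf F,\mathsf E)$ satisfy $1\leq a\leq Cd$ and $0\leq b\leq Cd$. We need four further facts.
\begin{itemize}
\item[(i)] The values of $Q$ on pairs from $\{\mathsf L,\mathsf M\}$ lie in $[0,Cd\,\varepsilon]$. This follows from $f^*M\leq CL$ and \eqref{zhang}.
\item[(ii)] Both $Q(\mathsf E,\mathsf L)$ and $-Q(\mathsf E,\mathsf E)$ are at most $Cd(1+\varepsilon)$. Indeed, $\mathsf E$ is effective and $\mathsf H-\mathsf E$ is nef, so $Q(\mathsf E,\mathsf L)\leq Q(\mathsf H,\mathsf L)$ and $-Q(\mathsf E,\mathsf E)\leq Q(\mathsf H-\mathsf E,\mathsf E)\leq Q(\mathsf H,\mathsf H)$. Now use (i) and the fact that the metrics of $\ms H$ and $\overline M$ are at a fixed finite distance.
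\item[(iii)] We have $Q(\mathsf E,\mathsf L)\geq\hh_L(R)$, because a component of $\mathsf E$ maps onto $R$.
\item[(iv)] We have $Q(\mathsf E,\mathsf M)=0$. Indeed, $[m]$ is a morphism on the N\'eron model which fixes the zero section. So the restriction of $m^{-2}[m]^*\ms H$ to $\ms E$ comes from a class of degree $O(m^{-2})$ on the base curve, and we let $m\to\infty$.
\end{itemize}
The classes $x\coloneqq a\mathsf L-d\mathsf M$ and $y\coloneqq d\mathsf E-b\mathsf L$ are orthogonal to $\mathsf F$. By (i) and (ii), we have $-Q(x,x)\leq Cd^3\varepsilon$ and $-Q(y,y)\leq Cd^3(1+\varepsilon)$. By (iv) and the Cauchy--Schwarz inequality,
$$ad\,Q(\mathsf E,\mathsf L)=Q(x,y)+ab\,Q(\mathsf L,\mathsf L)-bd\,Q(\mathsf L,\mathsf M)\leq Cd^3(\varepsilon+\sqrt\varepsilon).$$
The claim follows from (iii) and \eqref{zhang}.
\end{proof}

\begin{prop} \label{purity}
Let $Y\subset A$ be a subvariety which is not a coset and which is mapped by $f$ generically finitely onto $B$. Then $Y$ controls a prime divisor of $B$.
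\end{prop}

\begin{proof}
Let $V$ be the normalization of $B$ in a normal closure of $\Kbar(Y)/\Kbar(B)$. We have a rational map $\rho\colon V\dashrightarrow Y$, defined in codimension one. We claim that there are a prime divisor $R_0\subset V$ and an automorphism $\tau$ of $V$ over $B$ which fixes $R_0$ pointwise and satisfies $\rho\circ\tau\neq\rho$.

Otherwise, all inertia groups of prime divisors act trivially on $\Kbar(Y)$. Then the normalization $B_1$ of $B$ in the maximal separable subextension of $\Kbar(Y)/\Kbar(B)$ is \'etale over $B$ in codimension one. By the purity theorem of Zariski and Nagata it is \'etale, and by the theorem of Serre and Lang \cite[\S 18]{Mu} it is an abelian variety. Now $\Kbar(Y)\subset\Kbar(B_1)^{1/q}$ for a power $q$ of $p$. So $Y$ is dominated by the abelian variety $B_1^{(1/q)}$, and hence $Y$ is a coset. This contradiction proves the claim.

Let $W$ and $R$ be the closures of the images of $V$ and $R_0$ under $(\rho,\rho\circ\tau)$ in $A^2$. Then $W$ is an irreducible component of $Y\times_BY$, generically finite over $B$. The variety $R$ maps onto the image $D$ of $R_0$ in $B$, which is a prime divisor, so $R$ has codimension one in $W$. The diagonal contains $R$, but not $W$. For $d\coloneqq\deg(Y)$, the degrees of $W$, $R$ and $D$ are at most $Cd^2$.

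Let $\mu(Y)<\varepsilon\leq1$. By Lemma \ref{fibers} with $r=0$, there is a dense set of points of $B$ all of whose preimages in $Y$ have height at most $Cd\,\varepsilon$. Their preimages in $W$ are dense, so $\mu(W)\leq Cd\,\varepsilon$. Lemma \ref{contracted} for the difference map $A^2\to A$ gives $\mu(D)\leq C\mu(R)\leq Cd^5\sqrt\varepsilon$.
\end{proof}

\section{Reduction to divisors} \label{reduction}

We fix simple abelian varieties $A_1,\dots,A_m$, none of which is isogenous to a constant one. A \emph{subproduct} is the product of some of them. By Poincar\'e's reducibility theorem, every abelian subvariety of a subproduct has a complement up to isogeny which is again a subproduct.

\begin{lem} \label{noncoset divisors}
The prime divisors of a subproduct $B$ which are not cosets have a polynomial gap.
\end{lem}

\begin{proof}
Let $G$ be the largest abelian subvariety stabilizing the divisor $D$. Then $D$ is the preimage of an ample prime divisor $D'$ of $B/G$, and $\dim(B/G)\geq2$ as $D$ is not a coset. We write $B=B_1\times B_2$ with subproducts such that $B_1\to B/G$ is an isogeny. Every fiber of $D\to B_2$ is the preimage in $B_1$ of a translate of $D'$, so its components are ample. By Lemma \ref{fibers}, $D$ controls an ample prime divisor of $B_1$. There are finitely many possibilities for $B_1$, and Theorem \ref{divisors} applies to each.
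\end{proof}

\begin{lem} \label{simple}
Let $B$ be one of the $A_i$. The subvarieties $X$ with $0<\dim(X)<\dim(B)$ have a polynomial gap.
\end{lem}

\begin{proof}
We use induction on $e\coloneqq\dim(X)$. Let $X_j$ be the sum of $j$ copies of $X$. If $\dim(X_{j+1})=\dim(X_j)$, then $X_j$ is stable under $X-X$, and so $X_j=B$ by simplicity. Hence there is $j<\dim(B)$ with $X_j\neq B=X_{j+1}$. The variety $X$ controls $Y\coloneqq X\times X_j$, which is not a coset. The sum $Y\to B$ is surjective, and its general fibers have dimension $r=e+\dim(X_j)-\dim(B)<e$.

If $r=0$, we conclude with Proposition \ref{purity} and Theorem \ref{divisors}, as all prime divisors of $B$ are ample. If $r>0$, then the first projection is injective on the fibers, so $Y$ controls an $r$-dimensional subvariety of $B$ by Lemma \ref{fibers}. We conclude by induction.
\end{proof}

\begin{prop} \label{traceless}
The subvarieties of $A_1\times\dots\times A_m$ which are not cosets have a polynomial gap.
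\end{prop}

\begin{proof}
We use induction on $m$, starting with Lemma \ref{simple}. If some factor is an elliptic curve, we arrange that $A_1$ is one. Let $X'$ be the image of $X$ in $A_2\times\dots\times A_m$. If $X'$ is not a coset, we are done by induction. Otherwise, $X'$ projects finitely onto a subproduct $B$. The image of $X$ in $A_1\times B$ is again not a coset. So we may assume that $X\subset A_1\times B$ and that $X$ maps onto $B$.

The general fibers of $X\to B$ have dimension $r<\dim(A_1)$. If $r>0$, we use Lemmas \ref{fibers} and \ref{simple}. If $r=0$ and $A_1$ is an elliptic curve, then $X$ is a divisor and Lemma \ref{noncoset divisors} applies. In the remaining case, $X$ controls a prime divisor of $B$ by Proposition \ref{purity}. It is not a coset, since $B$ has no elliptic quotient, and Lemma \ref{noncoset divisors} applies again.
\end{proof}

\begin{lem} \label{constant part}
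Let $B$ be one of the $A_i$ and let $T$ be a constant abelian variety. The subvarieties of $B\times T$ which are generically finite over their image in $T$ and have positive dimensional image in $B$ have a polynomial gap.
\end{lem}

\begin{proof}
Let $X$ be such a subvariety, of dimension $e$. We may assume that the line bundle $L_T$ on $T$ is very ample and defined over $k$. Its sections over $k$ have canonical norm at most $1$. By \eqref{induction}, intersecting $X$ with $e-1$ general such sections gives an effective $1$-cycle of degree at most $\deg(X)$ and of height at most $\hh(X)$. No component of it is contracted in $T$. Some component is not contracted in $B$, because $(L_B\cdot L_T^{e-1}\cdot X)>0$. So we may assume that $X$ is a curve.

If $\dim(B)\geq2$, we apply Lemma \ref{simple} to the image of $X$ in $B$. Let $B$ be an elliptic curve. We fix an ample prime divisor $\Theta$ of $T$ over $k$. Since $\mu(\Theta)=0$, the curve $X$ controls the prime divisor $D\coloneqq X+(\{0\}\times\Theta)$ of $B\times T$. By Theorem \ref{divisors}, it is enough to show that $D$ is ample.

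As $B$ and $T$ have no common isogeny factor, an abelian subvariety stabilizing $D$ has the form $G_B\times G_T$. The fibers of $D$ over $B$ are finite unions of translates of $\Theta$, so $G_T=0$. If $G_B=B$, then $\Theta+t$ would be the same for all $t$ in the image of $X$ in $T$. This is impossible, because $\Theta$ has finite stabilizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A subvariety is exceptional if and only if its image under an isogeny is. So we may assume $A=A'\times T$ with $A'=A_1\times\dots\times A_m$ and $T$ constant. Let $X'$ and $Y$ be the images of $X$ in $A'$ and in $T$. Let $P$ be a maximal subproduct such that $X$ maps onto $P\times Y$. For a factor $B$ of $A'$ not occurring in $P$, let $X_B$ be the image of $X$ in $B\times P\times T$.

By maximality, the general fibers of $X_B\to P\times Y$ have dimension less than $\dim(B)$. If this dimension is positive for some $B$, we conclude with Lemmas \ref{fibers} and \ref{simple}. So we assume that all these maps are generically finite. Then $\dim(X)=\dim(P)+\dim(Y)$.

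Suppose that for some $B$ the image of $X$ in $B\times P$ has dimension greater than $\dim(P)$. Then the components of a general fiber of $X_B\to P$ satisfy the assumptions of Lemma \ref{constant part}, and we conclude with Lemma \ref{fibers}. If there is no such $B$, then $\dim(X')=\dim(P)$ and hence $X=X'\times Y$. As $X$ is not exceptional, $X'$ is not a coset, and Proposition \ref{traceless} finishes the proof.
\end{proof}

\section{Small points and the size of the exponent} \label{last}

\begin{proof}[Proof of Corollary \ref{count}]
Translating $X$, we may assume $a=0$. The claim is trivial for cosets. By induction on $e\coloneqq\dim(X)$, it suffices to show that if $X$ is not a coset, then its points of height at most $c\,d^{-\kappa}$ lie on a divisor of $X$ of degree at most $Cd^\kappa$. We follow the strategy of \cite{DP} and pass to the standard height $h$.

We may assume that $L$ embeds $A$ in $\PP^n$. Let $c_0$ bound $|\hh_L-h|$ and set $c_1\coloneqq2^{g+2}(1+c_0)$. By Theorem \ref{main}, there is an integer $m\leq Cd^\kappa$ such that $Y\coloneqq[m]X$ satisfies $\mu_L(Y)>c_0+c_1$. Its degree $\Delta$ is at most $m^{2e}d$, and \eqref{zhang} gives $h(Y)>c_1\Delta$. A general linear projection over $k$ is a morphism on the closure of $Y$ in the constant model. It maps $Y$ birationally onto a hypersurface $\{\Phi=0\}$ in $\PP^{e+1}$, where $\Phi$ is a form of degree $\Delta$ and height $h(\Phi)=h(Y)$.

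Let $\Sigma\subset\PP^{e+1}$ be the set of images of the points of $X$ of height at most $m^{-2}$. The points of $\Sigma$ have standard height at most $1+c_0$. Let $V_j$ be the space of forms of degree $j$. Suppose that every form in $V_{2\Delta}$ vanishing on $\Sigma$ is divisible by $\Phi$. Then $\Phi V_\Delta$ is cut out by at most $\dim(V_{2\Delta})$ linear conditions, each of height at most $2\Delta(1+c_0)$. By Gauss's lemma, the height of this subspace is $\dim(V_\Delta)h(\Phi)$. Hence
$$h(\Phi)\leq\frac{\dim(V_{2\Delta})}{\dim(V_\Delta)}\,2\Delta(1+c_0)\leq2^{e+2}(1+c_0)\Delta,$$
a contradiction. So some form of degree $2\Delta$ vanishes on $\Sigma$, but not on the hypersurface. It cuts out on $X$ a divisor of degree $2\Delta m^2d\leq Cd^\kappa$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slopes}]
All slopes of $A$ are at most $1-\sigma$. By the Dieudonn\'e--Manin classification, there is $b_0$ such that for all $a\geq1$ and $b\coloneqq\lceil(1-\sigma)a\rceil+b_0$, the isogeny $[p^b]$ factors through $F^a\colon A\to A^{(q)}$, where $q\coloneqq p^a$. We fix an ample prime divisor $\Theta$. As $\Kbar$ is perfect, $[p^b]^*\Theta$ is $q$ times an effective divisor. Any component $D$ of it is ample and satisfies $[p^b]D=\Theta$. Thus $D$ is not exceptional and
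$$\deg(D)\leq p^{2b}q^{-1}\deg(\Theta)\leq Cq^{1-2\sigma},\qquad\mu(D)=p^{-2b}\mu(\Theta)\leq Cq^{-(2-2\sigma)}.$$
The first claim follows for $a\to\infty$.

For odd $g\geq3$, we consider the Newton polygon with the two slopes $(g\pm1)/2g$. By \cite{O1}, the closure of the corresponding open stratum in the moduli space of principally polarized abelian varieties contains the supersingular points. So there is a curve over $k$ carrying an abelian scheme whose generic fiber $A$ has this polygon and which has a supersingular fiber. The polygon is not the sum of two symmetric ones, so $A$ is geometrically simple. It is not isogenous to a constant abelian variety, as the Newton polygon jumps. Hence $A^{\rm c}=0$, and $\sigma=(g-1)/2g$ gives $\kappa\geq g+1$.
\end{proof}

\end{document}
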